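\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gtwo}{\ensuremath{\mathrm{G}_2}}
\newcommand{\spins}{\ensuremath{\mathrm{Spin}(7)}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

\begin{document}

\title{Complete non-compact Spin$(7)$--manifolds from foliations with non-closed leaves}
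\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Foscolo constructed complete metrics with holonomy $\spins$ on Seifert circle bundles over asymptotically conical $\gtwo$--orbifolds. We extend his theorem to foliations by the orbits of a Killing field, whose leaves need not be closed. The transverse geometry may be asymptotically conical or ALC, and no rate of convergence is assumed. One cohomological condition is necessary and sufficient for the existence of collapsing $\spins$--metrics. The same proof treats $2$-dimensional foliations with a transverse Calabi--Yau structure.

For every value of the second Betti number we obtain a connected family of complete metrics with holonomy $\spins$ and volume growth $r^7$, in which tangent cones at infinity of dimensions $5$, $6$ and $7$ all occur densely. We also show that the Killing field can be varied far from the collapsed limit.
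\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct complete non-compact $8$-manifolds with holonomy $\spins$ by shrinking the leaves of a foliation. Our point of departure is a theorem of Foscolo \cite[Theorem A]{Fos}. It states that if $M^8\to B$ is a Seifert circle bundle over an asymptotically conical (AC) $\gtwo$--orbifold $(B,\varphi_0)$ and $c_1^{orb}(M)\cup[\varphi_0]=0$, then $M$ carries asymptotically locally conical (ALC) $\spins$--metrics that collapse to $B$ with bounded curvature. We show that neither the circle action nor the orbifold is needed. It is enough to have a nowhere vanishing Killing field, whose orbits may be dense in tori, and a $\gtwo$--structure transverse to its orbits.

\begin{mtheorem}\label{thm:A}
Let a torus $T$ act on a non-compact $8$-manifold $M$, and let $\xi$ be an element of its Lie algebra that vanishes nowhere on $M$. Assume that the foliation by the orbits of $\xi$ has a $T$--invariant transverse torsion-free $\gtwo$--structure $\varphi_0$ that is conical at infinity (Definition \ref{def:conical}). Let $e\in H^2_\bas(M)$ be the Euler class of the foliation. Then $M$ carries $T$--invariant torsion-free $\spins$--structures that collapse to $\varphi_0$ if and only if
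\[
e\cup[\varphi_0]=0\in H^5_\bas(M).
\]
In this case there are such structures $\Phi_\epsilon$ for all small $\epsilon>0$, whose metrics are complete and have quadratic curvature decay, uniformly in $\epsilon$. They have holonomy $\spins$ if $e\neq0$ and $\varphi_0$ has holonomy $\gtwo$.

The same holds for a foliation spanned by two pointwise independent elements of the Lie algebra, with a transverse Calabi--Yau structure $(\omega_0,\Omega_0)$. The condition is then $e^1\cup[\omega_0]=e^2\cup[\omega_0]=0$. The holonomy is $\spins$ if the Euler classes $e^1,e^2$ are independent and the transverse holonomy is $\mathrm{SU}(3)$.
\end{mtheorem}

Theorem \ref{thm:main} gives the precise statement.

\subsubsection*{Motivation and applications}

Foscolo's theorem is the case in which $T=S^1$ and $\varphi_0$ approaches a cone at a polynomial rate. It was modelled on the construction of ALC $\gtwo$--metrics by Foscolo--Haskins--Nordstr\"om \cite{FHN1}. The closest later work is due to Cavalleri \cite{Cav}, who constructed $\spins$--metrics on $T^2$--bundles over AC Calabi--Yau $3$-folds and orbifolds. His setting is the case $T=T^2$ of the last part of Theorem \ref{thm:A}. In all these results the leaves are closed and the base is AC with a polynomial rate.

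Theorem \ref{thm:A} allows non-closed leaves, asks for no rate, and allows the transverse geometry to be ALC itself. In the ALC case we require the asymptotic circle action to be part of the $T$--action. This is a natural requirement, since ALC $\gtwo$--manifolds of cyclic type always have a circle symmetry \cite[Theorem B]{FHN2}.

Non-closed leaves lead to a different geometry. If $\xi$ generates a dense subgroup of a torus of dimension $d$, the collapsed limit and, in the AC case, the tangent cone at infinity have dimension $8-d$. The volume growth is unaffected. Moreover $\xi$ becomes a continuous parameter, like the Reeb field in Sasaki geometry.

\begin{mtheorem}\label{thm:B}
For every $b\geq0$ there are a simply connected $8$-manifold $M$ with $b_2(M)=b$, an action of $\R^3/2\pi\Z^3$ on $M$, a non-empty open convex cone $\mathcal R\subset\R^3$ and a continuous function $\epsilon_0>0$ on $\mathcal R$ with the following property. $M$ carries complete invariant metrics $g_{\xi,\epsilon}$ with holonomy $\spins$, depending continuously on $\xi\in\mathcal R$ and $\epsilon\in(0,\epsilon_0(\xi))$, such that:
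\begin{enumerate}
\item $g_{\xi,\epsilon}$ has quadratic curvature decay and volume growth $r^7$;
\item its unique tangent cone at infinity has dimension $8-d$, where $d\in\{1,2,3\}$ is the rank over $\mathbb Q$ of the coordinates of $\xi$;
\item the family contains uncountably many homothety classes.
\end{enumerate}
\end{mtheorem}

As far as we know, these are the first metrics with holonomy $\spins$ whose tangent cone at infinity has dimension smaller than the order of volume growth. Calabi--Yau metrics with this property appear in the work of Min \cite{Min}. For $b=0$ the rational rays in $\mathcal R$ give the Seifert bundles of \cite[Theorem C]{Fos}. Thus the infinitely many asymptotic geometries found there belong to one connected family.

To vary $\xi$ we do not need the metric to be collapsed, or $\xi$ to be free of zeros.

\begin{mtheorem}\label{thm:C}
Let $\Phi$ be a $T$--invariant torsion-free $\spins$--structure asymptotic to a transverse $\gtwo$--cone. Then every sufficiently small deformation of the Killing field and of the cone is realised by a complete $T$--invariant torsion-free $\spins$--structure close to $\Phi$.
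\end{mtheorem}

See Theorem \ref{thm:open} for the precise statement. It applies to all the ALC metrics constructed by Lehmann \cite{Leh1}, for the whole range of circle lengths.

Two limitations should be noted. We do not know whether the families of Theorem \ref{thm:B} continue to all $\epsilon>0$: Theorem \ref{thm:C} gives openness, but we have no compactness result. Also, the hypothesis at infinity in Theorem \ref{thm:A} cannot be replaced by completeness alone (Remark \ref{rmk:counter}).

\subsubsection*{The adiabatic limit}

The proofs in \cite{FHN1,Fos,Cav} reduce the equation $d\Phi=0$ to a system on the base. We keep the $4$-form $\Phi$ as the unknown and put the parameters $\epsilon$ and $\xi$ into the exterior derivative. The cohomological condition provides a closed form that is almost admissible. We correct it by closed forms, prescribing the self-dual part in terms of the anti-self-dual part. The use of anti-self-dual $4$-forms as coordinates on the space of $\spins$--structures is due to Joyce \cite[\S\S 10.5, 13.6]{Joyce}, and was carried over to AC manifolds by Lehmann \cite{Leh2}. The cokernel of the linearisation consists of closed forms. As in \cite{Fos}, it matters that we can remove it without changing the cohomology class of $\varphi_0$.

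\subsubsection*{Analysis without a leaf space}

When the leaves are not closed there is no orbifold to work on. We add to the transverse Laplacian a term along the leaves, a familiar device for transversally elliptic operators. With the right weight this gives an elliptic operator on a smooth manifold with a cylindrical end, to which the classical theory applies.

\subsubsection*{Plan of the paper}

Section \ref{sec:analysis} sets up the linear analysis. Section \ref{sec:adiabatic} proves Theorems \ref{thm:A} and \ref{thm:C}. Section \ref{sec:examples} constructs transversally self-dual Einstein foliations from lattice polygons and proves Theorem \ref{thm:B}.

\section{Foliations with conical ends}\label{sec:analysis}

Throughout, $M$ is a connected $8$-manifold with an effective action of a torus $T$. We identify elements of the Lie algebra $\mathfrak t$ with vector fields, and \emph{invariant} means $T$--invariant. We assume that $M$ is obtained from a compact $T$--manifold with connected boundary $N$ by attaching the end $[1,\infty)\times N$. We extend the coordinate $r$ to a positive invariant function with $r\leq1$ off the end. We fix a cut-off function $\chi=\chi(r)\in[0,1]$ that vanishes for $r\leq2$ and equals $1$ for $r\geq3$.

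\subsection{Transverse structures}

Fix $k\in\{0,1,2\}$ and $k\leq l\leq4$, and set $n=8-l$. The index $a$ runs from $1$ to $k$ and the index $b$ from $1$ to $l$. Let $\xi_1,\dots,\xi_l\in\mathfrak t$ be such that the $\xi_a$ are pointwise independent on $M$ and the $\xi_b$ are pointwise independent on $N$. The $\xi_a$ span the foliation to be collapsed. The case $k=0$ is used only in Section \ref{sec:open}.

Choose invariant $1$-forms $\theta^b$ on $N$ dual to the $\xi_b$ and pull them back to the end. Extend the $\theta^a$ to invariant $1$-forms on $M$ dual to the $\xi_a$. We call a form \emph{basic} if it is invariant and its contraction with each $\xi_a$ vanishes. Basic forms make up a complex, with cohomology $H^\bullet_\bas(M)$. The forms $\kappa^a=d\theta^a$ are basic, and $e^a=[\kappa^a]$ are the \emph{Euler classes}.

Every invariant form is uniquely a sum $\sum_I\theta^I\wedge\alpha_I$, with $I\subset\{1,\dots,k\}$ and $\alpha_I$ basic. On invariant forms $d=d_0+\delta$, where
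\[
d_0(\theta^I\wedge\alpha_I)=(-1)^{|I|}\theta^I\wedge d\alpha_I,\qquad \delta=\textstyle\sum_a\kappa^a\wedge\iota_{\xi_a}.
\]
Let $\Lambda_\epsilon$ be the automorphism of $\Lambda^\bullet T^\ast M$ that multiplies each $\theta^a$ by $\epsilon$ and fixes the forms annihilated by the $\xi_a$. Then
\begin{equation}\label{eq:deps}
d_\epsilon:=\Lambda_\epsilon^{-1}\,d\,\Lambda_\epsilon=d_0+\epsilon\delta.
\end{equation}

A \emph{transverse torsion-free structure} is a basic $\gtwo$--structure $\varphi_0$ with $d\varphi_0=d\psi_0=0$ if $k=1$, where $\psi_0$ is the dual $4$-form. If $k=2$ it is a basic $\mathrm{SU}(3)$--structure with $d\omega_0=d\Omega_0=0$. In either case it defines a transverse Ricci-flat metric $g_B$ and an admissible $4$-form
\[
\Phi_0=\theta^1\wedge\varphi_0+\psi_0\quad\text{or}\quad
\Phi_0=\theta^1\wedge\theta^2\wedge\omega_0+\theta^1\wedge\Real\Omega_0-\theta^2\wedge\Imag\Omega_0+\tfrac12\omega_0^2,
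\]
with metric $g_0=g_B+\sum_a(\theta^a)^2$. If $k=0$ we take $\Phi_0$ to be an invariant torsion-free $\spins$--structure, with metric $g_0$. In all cases $d_0\Phi_0=0$.

Let $U$ be a small ball transverse to the leaves. Replacing $\theta^a$ by $dt_a$ identifies $d_0$, $\Phi_0$ and $g_0$ locally with the exterior derivative, the $\spins$--structure and the metric of the Riemannian product $\R^k\times U$. Moreover $d_0=d$ on $7$-forms, because $\delta\alpha=\sum_a\iota_{\xi_a}(\kappa^a\wedge\alpha)=0$. Hence the formal adjoint of $d_0$ is $d_0^\ast=-{\ast}d_0{\ast}$, and $\triangle_0=d_0d_0^\ast+d_0^\ast d_0$ satisfies the local identities of the Laplacian of $\R^k\times U$. In particular it commutes with $\ast$ and with the projection onto basic forms. By \emph{transverse holonomy} we mean the holonomy of $(U,g_B)$. It does not depend on $U$, since Einstein metrics are analytic.

\subsection{Weighted spaces and Fredholm theory}

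Cover $N$ by finitely many charts $(t,x)\in\R^l\times\R^{n-1}$ in which $\xi_b=\partial_{t_b}$. We call $dr,\ r\,dx_i,\ \theta^b$ an \emph{adapted coframe}. Fix $\gamma\in(0,1)$. A tensor is in $C^{j,\gamma}_\nu$ if it is locally $C^{j,\gamma}$ and its coefficients in the adapted coframes, multiplied by $r^{-\nu}$, are bounded in $C^{j,\gamma}$ as functions of $(\log r,t,x)$. Put $C^\infty_\nu=\bigcap_jC^{j,\gamma}_\nu$. Note that $d\theta^b\in C^\infty_{-2}$. Unless stated otherwise, all forms in these spaces are invariant.

\begin{definition}\label{def:conical}
The structure is \emph{conical at infinity} if there is an invariant metric $g_\Sigma$ on $N$, transverse to the $\xi_b$, such that the coefficients of
\[
g_0-\Big(dr^2+r^2g_\Sigma+\textstyle\sum_b(\theta^b)^2\Big)
\]
in the adapted coframes tend to zero as $r\to\infty$, together with all their derivatives in $(\log r,t,x)$.
\end{definition}

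We assume this from now on. The transverse geometry is AC when $l=k$ and ALC when $l=k+1$.

A first order operator $E$ is \emph{of cone type} if the coefficients of $rE$, in the adapted coframes and the coordinates $(\log r,t,x)$, are bounded with all derivatives. A family of such operators is \emph{continuous} if these coefficients vary continuously in every $C^j$--norm, uniformly on $M$. On forms that need not be invariant, define
\[
D=d-\delta-\chi\textstyle\sum_b\theta^b\wedge\mathcal L_{\xi_b},\qquad V=\big(\chi r^{-1}\mathcal L_{\xi_b}\big)_b,\qquad P=DD^\ast+D^\ast D+V^\ast V,
\]
with adjoints taken for $g_0$. These operators commute with $T$. On invariant forms $D=d_0$, $V=0$ and $P=\triangle_0$.

For $r\geq3$ the operator $rD$ differentiates only along $r\partial_r$ and $\partial_{x_i}-\sum_b\theta^b(\partial_{x_i})\partial_{t_b}$, and its coefficients are independent of $r$ up to terms in $C^\infty_{-1}$. So $D$, $V$ and $\delta$ are of cone type. The symbol of $D$ at a covector $\zeta$ is exterior multiplication by $\zeta'=\zeta-\chi\sum_b\zeta(\xi_b)\theta^b$. The symbol of $P$ is therefore
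\[
|\zeta'|^2+\chi^2r^{-2}\textstyle\sum_b\zeta(\xi_b)^2,
\]
which is positive for $\zeta\neq0$. By Definition \ref{def:conical}, the coefficients of $r^2P$ converge with all derivatives to those of an elliptic operator on $\R\times N$ that is invariant under translations of $\log r$. Since $P\Phi_0=0$ and $|\Phi_0|$ is constant, Schauder estimates give $\Phi_0\in C^\infty_0$.

\begin{prop}\label{prop:Fredholm}
There is a discrete set $\mathcal D\subset\R$ such that the following holds for $\nu\notin\mathcal D$. The operator $\triangle_0\colon C^{3,\gamma}_{\nu+2}\to C^{1,\gamma}_\nu$ is Fredholm. The kernel of $\triangle_0$ in $C^\infty_{-n-\nu}$ is finite-dimensional and decays at a slightly faster rate, and the image is its $L^2$--annihilator. The same is true on self-dual $4$-forms and on basic forms.
\end{prop}

\begin{proof}
We use the Fredholm theorem for elliptic operators on manifolds with a cylindrical end, due to Lockhart--McOwen \cite{LM} and, in H\"older spaces, to Maz'ya--Plamenevskii \cite{MP}; see also \cite[Chapter 4]{Mar}. It applies to any elliptic operator whose coefficients converge with all derivatives to those of a translation invariant elliptic operator. No rate is needed, since the difference has small norm far along the end. It states that outside a discrete set of weights the operator is Fredholm, its kernel is locally independent of the weight, and its image is the annihilator of the kernel of the adjoint in the dual weight.

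Apply this to $r^2P$, with cylindrical coordinate $\log r$. Since $P$ is formally self-adjoint and the volume form is comparable to $r^{n-1}dr\,dt\,dx$, the dual of the weight $\nu$ is $-n-\nu$. This proves the statement for $P$ on all forms. Averaging over $T$ is a bounded self-adjoint projection commuting with $P$. On invariant forms, so are the projections onto self-dual forms and onto basic forms.
\end{proof}

Let $\pi_\pm$ be the projections onto self-dual and anti-self-dual $4$-forms. For $\nu\in(-1,0)\setminus\mathcal D$, let $\mathcal K$ be the space of self-dual $v\in C^\infty_{-n-\nu}$ with $\triangle_0v=0$.

\begin{lemma}\label{lem:coker}
Every $v\in\mathcal K$ is in $L^2$ and satisfies $d_0v=d_0^\ast v=0$. The operator $\pi_+d_0d_0^\ast\colon C^{3,\gamma}_{\nu+2}\to C^{1,\gamma}_\nu$ on self-dual forms is Fredholm, and its image is the annihilator of $\mathcal K$.
\end{lemma}

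\begin{proof}
We have $v\in L^2$ because $n+2\nu>0$. Integrate $\langle\triangle_0v,v\rangle=0$ by parts over $\{r\leq R\}$. The boundary term is $O(R^{-n-2\nu-2})$, so $d_0v=d_0^\ast v=0$. Finally $\triangle_0u=2\pi_+d_0d_0^\ast u$ for self-dual $u$.
\end{proof}

\subsection{Primitives}

For a form $\alpha$ on the end put $\mathcal I\alpha=\int_2^r\iota_{\partial_r}\alpha$, the integrand being a path of forms on $N$. Then
\begin{equation}\label{eq:homotopy}
\alpha=\alpha|_{r=2}+d\,\mathcal I\alpha+\mathcal I\,d\alpha.
\end{equation}
A component with $q$ factors $dx_i$ that has order $r^\mu$ in an adapted coframe has order $r^{\mu+q}$ as a form on $N$. So if $\alpha\in C^\infty_{\mu-1}$ and $\mu+q>0$ for all components of $\iota_{\partial_r}\alpha$, then $\mathcal I\alpha\in C^\infty_\mu$.

\begin{lemma}\label{lem:primitive}
Let $\tau\in C^\infty_{\mu-1}$ be a closed basic $p$-form whose class in $H^p_\bas(M)$ vanishes. If $\mu+p-1>l-k$, then $\tau=d\beta$ for a basic form $\beta\in C^\infty_\mu$.
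\end{lemma}

\begin{proof}
Write $\tau=d\beta'$ with $\beta'$ basic, and set $\beta=\beta'-d(\chi\mathcal I\beta')$. By \eqref{eq:homotopy}, $\beta=\beta'|_{r=2}+\mathcal I\tau$ for $r\geq3$. Every component of a basic $(p-1)$-form on $N$ has $q\geq p-1-(l-k)>-\mu$. So both terms lie in $C^\infty_\mu$.
\end{proof}

\begin{lemma}\label{lem:five}
Let $k=2$ and $\nu\in(-1,0)$ with $\nu-1\notin\mathcal D$. Every closed basic $5$-form $\tau\in C^\infty_{\nu-1}$ is the differential of a basic form in $C^\infty_\nu$.
\end{lemma}

\begin{proof}
Basic $5$-forms and $6$-forms are transversally dual to basic $1$-forms and functions, and $g_B$ is Ricci-flat. So if $u$ is such a form and $\triangle_0u=0$, then $|u|^2$ is subharmonic on transversals by Bochner's formula. If $u$ also decays, it vanishes by the strong maximum principle.

Since $1-n-\nu<0$, Proposition \ref{prop:Fredholm} and elliptic regularity now give a basic $u\in C^\infty_{\nu+1}$ with $\triangle_0u=\tau$. The $6$-form $du\in C^\infty_\nu$ is harmonic and decays, so it vanishes. Hence $\tau=d(d_0^\ast u)$.
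\end{proof}

\subsection{Varying the vector field}\label{sec:vary}

Let $l=1$ and drop the indices. Let $(\xi_s,\theta_s)$ be a family of pairs as above, continuous in the $C^\infty$ topology. For $s$ near $0$ define an invariant automorphism $J_s$ of $T^\ast M$, and hence of $\Lambda^\bullet T^\ast M$, by
\[
J_s\theta_0=\theta_s,\qquad J_s\alpha=\alpha-\alpha(\xi_s)\theta_s\quad\text{if }\alpha(\xi_0)=0.
\]
It is defined on $M$ if $k=1$ and on the end if $k=0$. It takes an adapted coframe for $\xi_0$ to a coframe $dr,\ r\eta^i_s,\ \theta_s$, where the $\eta^i_s$ are local $1$-forms on $N$ that annihilate $\xi_s$. So $J_s$ identifies the weighted spaces for $\xi_0$ and $\xi_s$. Continuity in $s$ always refers to this identification.

The derivation $d-\theta_s\wedge\mathcal L_{\xi_s}$ sends $\theta_s$ to $d\theta_s$. It sends a form annihilated by $\xi_s$ to the part of its differential annihilated by $\xi_s$. It follows that the operators $D$ and $\delta$ defined by $(\xi_s,\theta_s)$, conjugated by $J_s$, are continuous families of cone type.

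\section{Highly collapsed $\spins$--metrics on foliated manifolds}\label{sec:adiabatic}

\subsection{Perturbing the exterior derivative}

Let $\Phi_0$ be the standard admissible form on $\R^8$. The map $h\mapsto\exp(h)^\ast\Phi_0$ on traceless symmetric endomorphisms has as its differential at $0$ an isomorphism onto $\Lambda^4_-$ \cite[\S10.5]{Joyce}. Near $\Phi_0$ its image is therefore the graph of a smooth $\spins$--equivariant map $F$, from a ball in $\Lambda^4_-$ to $\Lambda^4_+$, that vanishes to second order at $0$. So on $M$ the form $\Phi_0+\alpha$ is admissible whenever $\alpha$ is small and
\begin{equation}\label{eq:main}
\pi_+\alpha=F(\pi_-\alpha).
\end{equation}
For $\nu<0$ and small $\eta,\eta'\in C^{1,\gamma}_\nu$ we have
\begin{equation}\label{eq:quadratic}
\|F(\eta)-F(\eta')\|_{C^{1,\gamma}_{2\nu}}\leq C\big(\|\eta\|_{C^{1,\gamma}_\nu}+\|\eta'\|_{C^{1,\gamma}_\nu}\big)\|\eta-\eta'\|_{C^{1,\gamma}_\nu}.
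\end{equation}

\begin{prop}\label{prop:perturb}
Let $\nu\in(-1,0)\setminus\mathcal D$. Let $D_s$ be a continuous family of invariant operators of cone type with $D_0=D$, whose restrictions $d_s$ to invariant forms satisfy $d_s^2=0$. Suppose we are given, continuously in $s$,
\begin{enumerate}
\item $4$-forms $\beta_s\in C^\infty_\nu$ with $\beta_0=0$ and $d_s(\Phi_0+\beta_s)=0$;
\item linear maps $w_s$ from $\mathcal K$ to $d_s$--closed $4$-forms in $C^\infty_\nu$, with $\langle w_0v,v\rangle_{L^2}>0$ for $v\neq0$.
\end{enumerate}
Then for $s$ near $0$ there is $\alpha_s\in C^\infty_\nu$ such that $\Phi_0+\alpha_s$ is admissible and $d_s$--closed, and $\|\alpha_s\|_{C^{j,\gamma}_\nu}\leq C_j\|\beta_s\|_{C^{j,\gamma}_\nu}$ for all $j\geq1$.
\end{prop}

\begin{proof}
For self-dual $u\in C^{3,\gamma}_{\nu+2}$ and $v\in\mathcal K$ put $L_s(u,v)=d_sd_0^\ast u+w_sv$. This is a $d_s$--closed form in $C^{1,\gamma}_\nu$, and $L_s$ is continuous in operator norm. By Lemma \ref{lem:coker} and (2), $\pi_+L_0$ is a surjective Fredholm operator onto the self-dual forms in $C^{1,\gamma}_\nu$. Let $R$ be a bounded right inverse. For $s$ near $0$ the operators
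\[
G_s=L_sR\,(\pi_+L_sR)^{-1}
\]
are uniformly bounded and satisfy $\pi_+G_s=\mathrm{id}$ and $d_sG_s=0$. By \eqref{eq:quadratic} the map
\begin{equation}\label{eq:contraction}
\alpha\longmapsto\beta_s+G_s\big(F(\pi_-\alpha)-\pi_+\beta_s\big)
\end{equation}
is a contraction of a ball of radius $C\|\beta_s\|_{C^{1,\gamma}_\nu}$ in $C^{1,\gamma}_\nu$. Its fixed point $\alpha_s$ satisfies \eqref{eq:main} and $d_s\alpha_s=d_s\beta_s=-d_s\Phi_0$.

It remains to estimate higher derivatives. The form $\eta=\pi_-\alpha_s$ solves
\[
D_s\big(\eta+F(\eta)\big)=d_s\beta_s,\qquad V\eta=0.
\]
Exterior multiplication by a non-zero covector is injective on anti-self-dual forms. So the operator $r(D,V)$ has uniformly injective symbol on these forms, in the coordinates $(\log r,t,x)$. The same is true of the quasilinear system above when $s$ and $\|\eta\|_{C^0}$ are small. Interior Schauder estimates on unit balls in these coordinates give the result by induction on $j$.
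\end{proof}

\subsection{The adiabatic limit}

Let $k\in\{1,2\}$. Put $\sigma_0=\varphi_0$ if $k=1$ and $\sigma_0=\omega_0$ if $k=2$. Let $A\subset A'\subset T$ be the closures of the subgroups generated by the $\xi_a$ and by the $\xi_b$ respectively.

\begin{theorem}\label{thm:main}
For a transverse torsion-free structure that is conical at infinity, the following are equivalent.
\begin{enumerate}
\item[(a)] $e^a\cup[\sigma_0]=0$ in $H^\bullet_\bas(M)$ for every $a$.
\item[(b)] There are $\epsilon_i\to0$ and invariant torsion-free $\spins$--structures $\Phi_i$ such that $\Lambda_{\epsilon_i}^{-1}\Phi_i\to\Phi_0$ in $C^\infty_{loc}$.
\item[(c)] For every $\nu\in(-1,0)$ and all sufficiently small $\epsilon>0$ there is an invariant torsion-free $\spins$--structure $\Phi_\epsilon$, with $\|\Lambda_\epsilon^{-1}\Phi_\epsilon-\Phi_0\|_{C^{j,\gamma}_\nu}\leq C_j\epsilon$ for all $j$.
\end{enumerate}
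For small $\epsilon$ the metrics $g_\epsilon$ of the structures in \textup{(c)} have the following properties.
\begin{enumerate}
\item[(i)] They are complete, and $|\mathrm{Rm}|\leq Cr^{-2}$ with $C$ independent of $\epsilon$. As $\epsilon\to0$ they converge to $(M/A,g_B)$ in the pointed Gromov--Hausdorff sense.
\item[(ii)] They have volume growth $r^n$. Their unique tangent cone at infinity is the cone over $(N/A',g_\Sigma)$, which has dimension $8-\dim A'$.
\item[(iii)] If the $e^a$ are linearly independent and the transverse holonomy is $\gtwo$ (for $k=1$) or $\mathrm{SU}(3)$ (for $k=2$), then $g_\epsilon$ has holonomy $\spins$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Existence.} Assume (a). After decreasing $\nu$ slightly we have $\nu,\nu-1\notin\mathcal D$. We apply Proposition \ref{prop:perturb} with $s=\epsilon\geq0$ and $D_\epsilon=D+\epsilon\delta$. The form $\kappa^a\wedge\sigma_0\in C^\infty_{-2}$ has degree $6-k$, and $\nu+5-l>0$. So Lemma \ref{lem:primitive} gives basic forms $\beta^a\in C^\infty_\nu$ with $d\beta^a=\kappa^a\wedge\sigma_0$.

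If $k=1$ then $d_\epsilon\Phi_0=\epsilon\kappa^1\wedge\varphi_0$, and we take $\beta_\epsilon=-\epsilon\beta^1$. If $k=2$ then
\begin{multline*}
d_\epsilon\big(\Phi_0+\epsilon\,\theta^2\wedge\beta^1-\epsilon\,\theta^1\wedge\beta^2\big)\\
=\epsilon\big(\kappa^1\wedge\Real\Omega_0-\kappa^2\wedge\Imag\Omega_0\big)+\epsilon^2\big(\kappa^2\wedge\beta^1-\kappa^1\wedge\beta^2\big).
\end{multline*}
Both brackets on the right are closed basic $5$-forms in $C^\infty_{\nu-1}$. By Lemma \ref{lem:five} they have basic primitives $\beta',\beta''\in C^\infty_\nu$. We take
\[
\beta_\epsilon=\epsilon\big(\theta^2\wedge\beta^1-\theta^1\wedge\beta^2-\beta'\big)-\epsilon^2\beta''.
\]

Next let $v=\sum_I\theta^I\wedge v_I\in\mathcal K$. By Lemma \ref{lem:coker} each $v_I$ is closed. Let $w_0v$ be $v$ with the term $|I|=k$ removed. The Hodge star exchanges this term with the basic term $v_\emptyset$, so $\langle w_0v,v\rangle=\|w_0v\|^2\geq\frac12\|v\|^2$. If $k=1$, the form $w_0v$ is basic and closed, and we put $w_\epsilon=w_0$. If $k=2$, then $\delta w_0v=\kappa^1\wedge v_1+\kappa^2\wedge v_2$ is a closed basic $5$-form. By Lemma \ref{lem:five} it has a basic primitive $w'v\in C^\infty_\nu$, which we choose linearly in $v$. We put $w_\epsilon=w_0-\epsilon w'$. In both cases $d_\epsilon w_\epsilon=0$.

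Proposition \ref{prop:perturb} now gives $\alpha_\epsilon$. The form $\Phi_\epsilon=\Lambda_\epsilon(\Phi_0+\alpha_\epsilon)$ is admissible, and it is closed by \eqref{eq:deps}. This proves (c), which clearly implies (b).

\emph{Necessity.} Assume (b), and let $\sigma_i$ be the coefficient of $\theta^1\wedge\dots\wedge\theta^k$ in $\Lambda_{\epsilon_i}^{-1}\Phi_i$. Consider the terms with $|I|=k$ and $|I|=k-1$ in the equation $d_{\epsilon_i}\Lambda_{\epsilon_i}^{-1}\Phi_i=0$. They say that $\sigma_i$ is closed and that each $\kappa^a\wedge\sigma_i$ has a basic primitive. Since $\sigma_i\to\sigma_0$, it suffices to show that the exact basic forms are closed in the Fr\'echet space of closed basic forms. By the open mapping theorem this holds if $H^\bullet_\bas(M)$ is finite-dimensional.

Let $\Omega_{(a)}$ be the complex of invariant forms annihilated by $\xi_1,\dots,\xi_a$. Contraction with $\xi_a$ gives a short exact sequence $0\to\Omega^\bullet_{(a)}\to\Omega^\bullet_{(a-1)}\to\Omega^{\bullet-1}_{(a)}\to0$. So $H^{p-2}_{(a)}\to H^p_{(a)}\to H^p_{(a-1)}$ is exact. Since $H^\bullet_{(0)}=H^\bullet(M)$ is finite-dimensional, induction on $a$ and $p$ proves (a).

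\emph{Geometry.} Let $g'_\epsilon=g_B+\epsilon^2\sum_a(\theta^a)^2$. By (c), $|g_\epsilon-g'_\epsilon|_{g'_\epsilon}\leq C\epsilon r^\nu$. This gives completeness and the volume growth. Replace $\theta^a$ by $\epsilon\theta^a$ in an adapted coframe. The structure functions of the new coframe are bounded in $C^\infty_{-1}$, uniformly in $\epsilon$. The coefficients of $g_\epsilon$ are independent of $t$ and uniformly bounded in $C^\infty_0$. This gives the curvature bound on the end, and foliated charts give it in the same way on the compact part.

The $g'_\epsilon$--distance between two $A$--orbits does not depend on $\epsilon$, because any curve can be made orthogonal to the leaves by moving it along them. Large bounded subsets of the span of the $\xi_a$ have arbitrarily dense image in $A$. Hence the diameters of the $A$--orbits tend to zero on compact sets, which proves (i).

On $\{r\geq cR\}$, for fixed $c>0$ and $\epsilon$, the metric $R^{-2}g_\epsilon$ is $(1+o(1))$--bi-Lipschitz to $d\rho^2+\rho^2g_\Sigma+R^{-2}h$ as $R\to\infty$. Here $\rho=r/R$ and $h$ is a constant diagonal quadratic form in the $\theta^b$. The complement has diameter $O(c)$. So the same argument, applied to $A'$, proves (ii).

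\emph{Holonomy.} Suppose (iii) fails along a sequence $\epsilon\to0$. By Berger's classification \cite[\S10.5]{Joyce}, the universal cover of $(M,g_\epsilon)$ then has a non-zero parallel $1$-form or a non-zero parallel section of $\Lambda^2_7$. Pass to a subsequence on which the same alternative holds, and let $W_\epsilon\neq0$ be the space of these parallel forms.

The pull-backs of $\Phi_\epsilon$ by the maps $(t,x)\mapsto\exp(\epsilon^{-1}\sum_at_a\xi_a)x$ converge smoothly to the product structure on $\R^k\times U$. So unit elements of $W_\epsilon$ subconverge to unit parallel forms on the product. There, the parallel $1$-forms are spanned by the $dt_a$. If $k=1$ there are no parallel $2$-forms. If $k=2$ they have the form $c\,dt_1\wedge dt_2+c'\omega_0$, and $c\neq0$ for a non-zero element of $\Lambda^2_7$, since such elements are non-degenerate. Hence for small $\epsilon$ the evaluation at a base point,
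\[
\alpha\mapsto(\alpha(\xi_a))_a\ \text{ on $1$-forms},\qquad \alpha\mapsto\alpha(\xi_1,\xi_2)\ \text{ on $2$-forms},
\]
is injective on $W_\epsilon$. We claim that the evaluation does not depend on the point.

For a $1$-form, $d(\alpha(\xi_a))=\mathcal L_{\xi_a}\alpha$ is parallel. So $\alpha(\xi_a)$ is affine along geodesics. It is also bounded, hence constant. In the case of $2$-forms, $W_\epsilon$ is a line on which $\mathcal L_{\xi_a}$ is skew, hence zero. So $\iota_{\xi_1}\alpha$ is closed and $\alpha(\xi_1,\xi_2)$ is constant. This proves the claim.

By injectivity, deck transformations now act trivially on $W_\epsilon$. In either case we obtain a closed $1$-form on $M$ whose values on the $\xi_a$ are constants $c_a$, not all zero. Its average over $T$ differs from $\sum_ac_a\theta^a$ by a basic form. So $\sum_ac_ae^a=0$, a contradiction.
\end{proof}

\begin{remark}\label{rmk:counter}
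Some hypothesis at infinity is needed. Let $B=\R\times T^6$ with its flat $\gtwo$--structure, and let $M\to B$ be the circle bundle whose curvature is a non-zero integral constant primitive $(1,1)$--form $\kappa$ on $T^6$. Then $e\cup[\varphi_0]=[\kappa\wedge\Real\Omega]=0$. However, $M$ has two ends and its fundamental group is not virtually abelian. By the theorems of Cheeger--Gromoll \cite{CG} it has no complete Ricci-flat metric.
\end{remark}

\subsection{Deformations away from the collapsed limit}\label{sec:open}

Let $\xi\in\mathfrak t$ be nowhere zero on $N$. It may now have zeros in the compact part of $M$. A \emph{transverse $\gtwo$--cone} for $\xi$ is given by an invariant $\mathrm{SU}(3)$--structure $(\omega,\Omega)$ on $N$, transverse to $\xi$, with $d\omega=3\Real\Omega$ and $d\Imag\Omega=-2\omega^2$. We set
\[
\varphi_C=r^2dr\wedge\omega+r^3\Real\Omega,\quad \psi_C=\tfrac12r^4\omega^2-r^3dr\wedge\Imag\Omega,\quad \Phi_C=\theta\wedge\varphi_C+\psi_C.
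\]
We say that $\Phi$ is \emph{asymptotic} to the cone if $\Phi-\Phi_C\in C^\infty_\nu$ on the end for some $\nu<0$. Note that the length of $\xi$ then tends to $1$, so rescaling $\xi$ plays the role of varying $\epsilon$.

\begin{theorem}\label{thm:open}
Let $(\xi_s,\omega_s,\Omega_s)$ be a family of transverse $\gtwo$--cones, continuous in the $C^\infty$ topology. Let $\Phi$ be an invariant torsion-free $\spins$--structure on $M$ asymptotic to the cone with $s=0$. Then for $s$ near $0$ there is an invariant torsion-free $\spins$--structure $\Phi_s$ asymptotic to the cone with parameter $s$, and $\Phi_s\to\Phi$ in $C^\infty_{loc}$ as $s\to0$. If $\Phi$ has holonomy $\spins$, so does $\Phi_s$.
\end{theorem}

\begin{proof}
We use Proposition \ref{prop:perturb} with $k=0$, $l=1$ and $\Phi_0=\Phi$. After increasing $\nu$ we have $\nu\in(-1,0)\setminus\mathcal D$. Choose $\theta_s$ continuously and let $J_s$ be as in Section \ref{sec:vary}. The forms $J_s^{-1}\varphi_{C,s}$ have $r$--independent coefficients and are close to $\varphi_{C,0}$. So we may compose $J_s$ with an invariant transverse automorphism, with $r$--independent coefficients and continuous in $s$, to arrange that $J_s\Phi_{C,0}=\Phi_{C,s}$. Extend $J_s$ to $M$ by cutting off $J_s-\mathrm{id}$ in $\{1<r<2\}$. Put $D_s=J_s^{-1}(d-\chi\theta_s\wedge\mathcal L_{\xi_s})J_s$, so that $d_s=J_s^{-1}dJ_s$.

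The form $\Gamma_s=-\frac13r^3\theta_s\wedge\omega_s-\frac14r^4\Imag\Omega_s$ satisfies
\[
d\Gamma_s=\Phi_{C,s}-\tfrac13r^3d\theta_s\wedge\omega_s,
\]
and the last term lies in $C^\infty_{-1}$. So $\Phi-d\Gamma_0$ is closed and lies in $C^\infty_\nu$. By \eqref{eq:homotopy} it equals $\tau+d\eta$ on the end, where $\tau$ is a closed invariant $4$-form on $N$ and $\eta\in C^\infty_{\nu+1}$. Define a closed form on $M$ by
\[
\Phi'_s=\Phi+d\big(\chi(\Gamma_s+J_s\eta-\Gamma_0-\eta)\big).
\]
For $r\geq3$ we have
\[
J_s^{-1}\Phi'_s=\Phi_{C,0}-\tfrac13J_s^{-1}(r^3d\theta_s\wedge\omega_s)+J_s^{-1}\tau+d_s\eta.
\]
The last three terms are continuous in $C^\infty_{-1}$, $C^\infty_{-3}$ and $C^\infty_\nu$ respectively. So $\beta_s=J_s^{-1}\Phi_s'-\Phi$ satisfies hypothesis (1).

A form $v\in\mathcal K$ is closed and decays faster than $r^{-6}$. Hence on the end $v=d\eta_v$, where $\eta_v=-\int_r^\infty\iota_{\partial_r}v\in C^\infty_{-6-\nu}$. The form $w_0v=v-d(\chi\eta_v)$ is closed and has compact support. Since $d^\ast v=0$, we have $\langle w_0v,v\rangle=\|v\|^2$. So $w_s=J_s^{-1}w_0$ satisfies hypothesis (2).

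We take $\Phi_s=J_s(\Phi+\alpha_s)$. If the holonomy were smaller than $\spins$ along a sequence $s\to0$, then parallel $1$-forms or $2$-forms on a fixed ball would subconverge to a non-zero parallel form for $\Phi$. By analyticity $\Phi$ would not have holonomy $\spins$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Transversally self-dual Einstein foliations}

We use the quaternionic K\"ahler quotients of Galicki--Lawson \cite{GL}, with real weights. For integral weights these toric quotients were studied by Boyer--Galicki--Mann--Rees \cite{BGMR} and Calderbank--Singer \cite{CS}, and the convexity condition below comes from that theory.

\begin{definition}
Let $m\geq3$ and $\bv_1,\dots,\bv_m\in\Z^3$. Put $\bv_0=-\bv_m$ and $\bw_j=\bv_j-\bv_{j-1}$. We call this an \emph{admissible polygon} if
\begin{enumerate}
\item[(P1)] the $\bv_j$ generate $\Z^3$;
\item[(P2)] each pair $\bv_{j-1},\bv_j$ extends to a basis of $\Z^3$;
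\item[(P3)] the cone $\mathcal R=\{\xi\in\R^3:\det(\xi,\bw_i,\bw_j)>0\text{ for all }i<j\}$ is not empty.
\end{enumerate}
\end{definition}

Admissible polygons exist for every $m$. For $m=3$ take the standard basis. Then $\mathcal R$ consists of the vectors $p_1\bw_1-p_2\bw_2+p_3\bw_3$ with all $p_j>0$.

For $m\geq4$ take $\bv_j=(j,y_j,1)$ with $y_j-y_{j-1}=j$ for $2\leq j<m$. Choose $y_m$ so that $y_m-y_{m-1}\geq m$ and $y_m-y_1\equiv1$ modulo $m-1$. Then $\bw_2,\bw_3,\bv_1$ is a basis of $\Z^3$. The vectors $\bw_2,\dots,\bw_m$ and $\bv_m-\bv_1$ are primitive in $\Z^2\times0$, which gives (P2). For $\xi=(0,L,1)$ the determinant in (P3) is $(y_j-y_{j-1})-(y_i-y_{i-1})>0$ if $i\geq2$, and $2L+O(1)$ if $i=1$. So $\xi\in\mathcal R$ for large $L$.

\begin{prop}\label{prop:SDE}
An admissible polygon determines a closed simply connected $5$-manifold $S$ with $b_2(S)=m-3$ and an effective action of $T=\R^3/2\pi\Z^3$. Every $\xi\in\mathcal R$ is nowhere zero on $S$, and its orbits have an invariant transverse self-dual Einstein metric $g_Q$. This metric depends smoothly on $\xi$, and its scalar curvature is a positive constant independent of $\xi$.
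\end{prop}

\begin{proof}
The torus $\hat T=\mathrm U(1)^m/\{\pm1\}$ acts on $\HH\PP^{m-1}$ by left multiplication. Its lattice, divided by $2\pi$, has the basis
\[
\hat\bv_j=\tfrac12(e_1+\dots+e_j-e_{j+1}-\dots-e_m),\qquad 1\leq j\leq m.
\]
Put $\hat\bv_0=-\hat\bv_m$. The linear map $W\colon e_j\mapsto\bw_j$ sends $\hat\bv_j$ to $\bv_j$. By (P1) it defines a surjection $\hat T\to T$ whose kernel $K$ is a torus of dimension $m-3$. For $\xi\in\mathcal R$ let $\mathfrak g_\xi=W^{-1}(\R\xi)$. The zero set of the moment map of $\mathfrak g_\xi$ is
\[
X_\xi=\big\{[u]\ :\ \bar u_jiu_j=\lambda(\bw_j)\text{ for all $j$, for some linear }\lambda\colon\R^3/\R\xi\to\Imag\HH\big\}.
\]
The map $u_j\mapsto\bar u_jiu_j$ identifies $\HH/\mathrm U(1)$ with $\Imag\HH$. So $X_\xi/\hat T$ is the space of maps $\lambda\neq0$ modulo rotations and scaling. This is a closed disc, whose boundary consists of the maps of rank one.

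We compute the stabilisers. An element of $\hat T$ fixes $[u]$ if $e^{it_j}u_j=u_jq$ for all $j$ and some unit quaternion $q$. Conjugation by $q$ then fixes $\lambda$. If $\lambda$ has rank two, then $q=\pm1$ and no $u_j$ vanishes, so the stabiliser is trivial.

If $\lambda$ has rank one, we may assume that $\lambda=i\ell$ with $\ell$ real. Then $q=e^{is}$. The condition on $t_j$ is $t_j\equiv s\operatorname{sign}\ell(\bw_j)$ if $\ell(\bw_j)\neq0$, and there is no condition otherwise. Since $\xi\in\mathcal R$, the images of the $\bw_j$ in $\R^3/\R\xi$ lie in an open half-plane, in strict angular order. So the signs of the $\ell(\bw_j)$ are $\pm(+,\dots,+,-,\dots,-)$, with at most one zero, placed between the two blocks (either of which may be empty). The stabiliser is therefore the circle generated by some $\hat\bv_j$ or the $2$-torus generated by some pair $\hat\bv_{j-1},\hat\bv_j$. Every such circle occurs, and each of the $m$ tori occurs on exactly one orbit.

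By (P2) these stabilisers inject into $T$, so $K$ acts freely on $X_\xi$. Moreover
\[
2\det(\xi,\bv_{j-1},\bv_j)=\sum_{i<j}\det(\xi,\bw_i,\bw_j)+\sum_{i>j}\det(\xi,\bw_j,\bw_i)>0,
\]
so $\mathfrak g_\xi$ acts locally freely. Hence the moment map vanishes transversally \cite{GL}, and $X_\xi$ is a closed manifold of dimension $m+2$ that varies smoothly with $\xi$. Put $S_\xi=X_\xi/K$. Since $\mathcal R$ is convex, the equivariant Ehresmann theorem identifies all the $S_\xi$ with one $T$--manifold $S$, on which $\xi$ has no zeros.

The metric of $\HH\PP^{m-1}$ induces a metric transverse to the orbits of $\mathfrak g_\xi$, and hence a metric $g_Q$ on $S$ transverse to $\xi$. For rational $\xi$ this is the quotient metric of \cite{GL}. It is self-dual and Einstein, with scalar curvature determined by that of $\HH\PP^{m-1}$. The same holds for all $\xi$ by continuity.

The free orbits in $S$ form the product of an open disc and $T$, and their complement has codimension two. So $\Z^3=\pi_1(T)$ surjects onto $\pi_1(S)$. The circle generated by $\bv_j$ has a fixed point, so $\pi_1(S)=1$ by (P1). Finally, Oh \cite{Oh} showed that a closed simply connected $5$-manifold with an effective $T^3$--action and exactly $m$ circle orbits has $b_2=m-3$.
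\end{proof}

\subsection{Connected families of $\spins$--metrics}

Let $M\to S$ be the bundle of transverse anti-self-dual $2$-forms. As $\xi$ varies we identify these Euclidean bundles equivariantly with a fixed one. Let $N$ be the unit sphere bundle. Choose invariant $1$-forms $\theta_\xi$ on $S$ with $\theta_\xi(\xi)=1$, smoothly in $\xi$, and pull them back to $M$.

Bryant and Salamon \cite{BS} define, by a local formula, a torsion-free $\gtwo$--structure on the bundle of anti-self-dual $2$-forms of any self-dual Einstein $4$-manifold with positive scalar curvature. Its metric is
\[
(1+|z|^2)^{-1/2}|\nabla z|^2+c\,(1+|z|^2)^{1/2}g_Q,
\]
where $z$ is the fibre coordinate and $c>0$ depends only on the scalar curvature. Applied to transversals, this gives an invariant transverse torsion-free $\gtwo$--structure $\varphi_\xi$ on $M$. With $r=2|z|^{1/2}$ on the end, $\varphi_\xi$ differs from a transverse $\gtwo$--cone by a form in $C^\infty_{-4}$. So Definition \ref{def:conical} holds with $k=l=1$. The cones, and the forms $\varphi_\xi\in C^\infty_0$, depend continuously on $\xi$.

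\begin{lemma}\label{lem:toric}
For every $\xi\in\mathcal R$ the following hold.
\begin{enumerate}
\item $d\theta_\xi\wedge\varphi_\xi=d\beta_\xi$ for a basic form $\beta_\xi\in C^\infty_{-1}$ depending continuously on $\xi$.
\item The Euler class is non-zero and the transverse holonomy is $\gtwo$.
\item $\mathcal K=0$ for every $\nu\in(-1,0)\setminus\mathcal D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Basic $5$-forms on $S$ vanish. So the homotopy formula for the fibrewise retraction onto $S$ gives a basic primitive. It lies in $C^\infty_{-1}$ by the estimate after \eqref{eq:homotopy}, and it is continuous in $\xi$. The retraction also shows that $H^\bullet_\bas(M)=H^\bullet_\bas(S)$.

(2) If $e=0$, then $S$ has a closed $1$-form that equals $1$ on $\xi$. This is impossible because $S$ is closed and simply connected. If the transverse holonomy were smaller than $\gtwo$, a transversal through a point of the zero section would have a non-zero parallel vector field \cite[\S10.2]{Joyce}. The zero section is totally geodesic, so the tangential and normal parts of this field are parallel along it. The first vanishes because $g_Q$ has positive Ricci curvature. The second vanishes because the curvature of $\Lambda^-$ spans $\mathfrak{so}(3)$.

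(3) The space $H^1_\bas(S)$ injects into $H^1(S)=0$. The leaves are geodesics of $g_Q+\theta_\xi^2$, so basic Poincar\'e duality \cite{KT} gives $H^3_\bas(M)=H^3_\bas(S)=0$. Let $v=\theta_\xi\wedge v_3+v_4\in\mathcal K$. The basic form $v_3$ is closed, coclosed and $O(r^{-6})$. By Lemma \ref{lem:primitive}, $v_3=d\sigma$ with $\sigma\in C^\infty_{-1}$. Integration by parts gives $\|v_3\|^2=\langle\sigma,d_0^\ast v_3\rangle=0$. Since $v$ is self-dual, $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take an admissible polygon with $m=b+3$. The manifold $M$ retracts onto $S$, so it is simply connected and $b_2(M)=b$. By Lemma \ref{lem:toric}, Theorem \ref{thm:main} applies to each $\xi\in\mathcal R$. We must choose the solutions continuously, although the set $\mathcal D$ varies with $\xi$.

Given $\xi_0$, choose $\nu\in(-1,-\frac12)$ outside the corresponding set $\mathcal D$. Since $\mathcal K=0$, the operator $\pi_+d_\epsilon d_0^\ast$ is surjective in weight $\nu$ at $(\xi_0,0)$. By Section \ref{sec:vary} it depends continuously on $(\xi,\epsilon)$. As in Proposition \ref{prop:perturb}, we obtain near $(\xi_0,0)$ a continuous family of bounded operators
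\[
G_{\xi,\epsilon}\colon\pi_+C^{1,\gamma}_{-1}\longrightarrow C^{1,\gamma}_{-1/2},\qquad \pi_+G_{\xi,\epsilon}=\mathrm{id},\qquad d_\epsilon G_{\xi,\epsilon}=0.
\]
These conditions are convex and no longer involve $\nu$. So a partition of unity on $\mathcal R$ gives such a family on a neighbourhood of $\mathcal R\times\{0\}$.

By \eqref{eq:quadratic}, $F$ maps small forms in $C^{1,\gamma}_{-1/2}$ to $C^{1,\gamma}_{-1}$. Hence \eqref{eq:contraction}, with $\beta_s=-\epsilon\beta_\xi$, is a contraction of a small ball in $C^{1,\gamma}_{-1/2}$ for small $\epsilon$, locally uniformly in $\xi$. Its fixed point is continuous in $(\xi,\epsilon)$. The Schauder estimates are locally uniform too. So the resulting structures vary continuously in $C^\infty_{loc}$ and satisfy Theorem \ref{thm:main}(c) with $\nu=-\frac12$.

The proof of Theorem \ref{thm:main}(iii) applies equally to sequences $(\xi_i,\epsilon_i)\to(\xi,0)$. So the holonomy is $\spins$ for $\epsilon$ below a positive continuous function $\epsilon_0(\xi)$. The closure of the flow of $\xi$ has dimension $d$, and (1) and (2) follow from Theorem \ref{thm:main}(i) and (ii).

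To prove (3), fix one metric $g$ of the family. Its curvature is non-zero and tends to zero at infinity, so its isometry group $\mathrm{Isom}(g)$ is compact. A homothety from $g_{\xi,\epsilon}$ to $g$ induces a homomorphism $T\to\mathrm{Isom}(g)$. The elements of $\mathfrak t$ that have bounded length for $g_{\xi,\epsilon}$ are exactly the multiples of $\xi$, since any other element grows linearly along a generic ray. So the conjugacy class of the homomorphism determines $\R\xi$. There are only countably many conjugacy classes of homomorphisms from a torus to a compact Lie group. Hence each homothety class accounts for only countably many of the rays in $\mathcal R$.
\end{proof}

\subsection{Examples far from the collapsed limit}

Let $m=3$. Then $K$ is trivial. After replacing $u_2$ by $ju_2$, the vector field $\xi$ acts on $\HH\PP^2$ with positive weights $(p_1,p_2,p_3)$, and $S=S^5$. Integral weights give the weighted projective planes used in \cite[Theorem C]{Fos}. For equal weights, $N$ is the Aloff--Wallach space $N(1,-1)$, and the transverse cone is the cone over the homogeneous nearly K\"ahler flag manifold.

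Lehmann \cite[Theorems A and B]{Leh1} constructed two $1$-parameter families of $\mathrm{SU}(3)\times\mathrm U(1)$--invariant ALC metrics with holonomy $\spins$ asymptotic to this model. They live on the rank $3$ bundle over $S^5$ and on the universal quotient bundle over $\C\PP^2$, and each family runs from a collapsed limit to an AC limit. In the second family $\xi$ vanishes along $\C\PP^2$.

Apply Theorem \ref{thm:open} to the maximal torus of $\mathrm{SU}(3)\times\mathrm U(1)$ and to the cones of the previous subsection. It shows that each of these ALC metrics deforms to complete metrics with holonomy $\spins$ for all weights $(p_1,p_2,p_3)$ sufficiently close to its own. By the argument for Theorem \ref{thm:main}(ii), their tangent cones at infinity again have dimension $5$, $6$ or $7$, according to the rank of the weights over $\mathbb Q$.

\begin{thebibliography}{99}

\bibitem{BGMR} C.~P. Boyer, K. Galicki, B.~M. Mann and E.~G. Rees, \emph{Compact $3$-Sasakian $7$-manifolds with arbitrary second Betti number}, Invent. Math. 131 (1998).

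\bibitem{BS} R.~L. Bryant and S.~M. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. 58 (1989).

\bibitem{CS} D.~M.~J. Calderbank and M.~A. Singer, \emph{Toric selfdual Einstein metrics on compact orbifolds}, Duke Math. J. 133 (2006).

\bibitem{Cav} N. Cavalleri, \emph{Complete non-compact $\mathrm{Spin}(7)$-manifolds from $T^2$-bundles over AC Calabi Yau manifolds}, arXiv:2407.19486.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{Fos} L. Foscolo, \emph{Complete non-compact $\mathrm{Spin}(7)$-manifolds from self-dual Einstein $4$-orbifolds}, Geom. Topol. 25 (2021); arXiv:1901.04074.

\bibitem{FHN1} L. Foscolo, M. Haskins and J. Nordstr\"om, \emph{Complete noncompact $\mathrm G_2$-manifolds from asymptotically conical Calabi--Yau $3$-folds}, Duke Math. J. 170 (2021).

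\bibitem{FHN2} L. Foscolo, M. Haskins and J. Nordstr\"om, \emph{Complete noncompact $\mathrm G_2$-manifolds with ALC asymptotics}, arXiv:2604.14704.

\bibitem{GL} K. Galicki and H.~B. Lawson, \emph{Quaternionic reduction and quaternionic orbifolds}, Math. Ann. 282 (1988).

\bibitem{Joyce} D.~D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{KT} F.~W. Kamber and Ph. Tondeur, \emph{Duality for Riemannian foliations}, Proc. Sympos. Pure Math. 40, Part 1 (1983).

\bibitem{Leh1} F. Lehmann, \emph{Geometric transitions with $\mathrm{Spin}(7)$ holonomy via a dynamical system}, Comm. Math. Phys. 394 (2022); arXiv:2012.11758.

\bibitem{Leh2} F. Lehmann, \emph{Deformations of asymptotically conical $\mathrm{Spin}(7)$-manifolds}, Comm. Anal. Geom. 32 (2024).

\bibitem{LM} R.~B. Lockhart and R.~C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).

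\bibitem{Mar} S.~P. Marshall, \emph{Deformations of special Lagrangian submanifolds}, D.Phil. thesis, University of Oxford, 2002.

\bibitem{MP} V.~G. Maz'ya and B.~A. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978).

\bibitem{Min} D. Min, \emph{The asymptotic behavior of the steady gradient K\"ahler--Ricci soliton of the Taub-NUT type of Apostolov and Cifarelli}, arXiv:2411.04553.

\bibitem{Oh} H.~S. Oh, \emph{Toral actions on $5$-manifolds}, Trans. Amer. Math. Soc. 278 (1983).

\end{thebibliography}

\end{document}
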